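\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\fu}{\mathfrak u}
\newcommand{\LS}{L_{\mathrm{SS}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\full}{\mathsf{full}}

\title{Logarithmic Jams in the Large Deviation of a Driven Tracer\\ for the Two-dimensional Symmetric Simple Exclusion Process}
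\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a large deviation principle with speed $t/\log t$ for the velocity of a tracer driven through the two-dimensional symmetric simple exclusion process, at every density $\rho\in(0,1)$ and every nonzero field. If $v$ is the typical velocity, the velocity $av$ with $0\le a\le1$ has cost $4\pi(1-a)\arccos^2\sqrt\rho$, and all other velocities are exponentially unlikely. The proof extends the logarithmic multi-scale and cancellation method of Qi \cite{Qi} to a singularity whose centre moves and acts on the particles. It also gives the sharp survival asymptotics of a random walk among planar exclusion traps.
\end{abstract}

\tableofcontents

\section{Introduction}

A particle pulled through a crowded medium acquires a mean velocity. Large deviation theory asks how unlikely the other velocities are. In a rapidly mixing medium their probabilities decay exponentially in time. In the symmetric simple exclusion process (SSEP), mass is conserved and density fluctuations relax slowly, so the medium may hold the particle back at a much smaller cost.

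We study this question on $\ZZ^2$. Our contribution is the following.
\begin{itemize}
\item We solve the slow-down problem for the planar driven tracer. We find all velocities of subexponential cost, and prove matching upper and lower bounds for them at speed $t/\log t$. The constant is explicit and does not depend on the field.
\end{itemize}

\begin{definition}\label{def:model}
Let $\mathcal N=\{\pm e_1,\pm e_2\}$. Fix $\rho\in(0,1)$ and rates $q:\mathcal N\to(0,\infty)$. Define the \underline{field} $\E\in\mathbb R^2$ by
\[
q(z)=e^{2\E\cdot z}q(-z),
\]
and assume $\E\ne0$. The \underline{tracer} starts at $X_0=0$. Every other site carries a \underline{ball} of value $1$ (a particle) or $0$ (a hole). The values are independent with law $\mathrm{Bern}(\rho)$. The dynamics is driven by independent Poisson clocks.
\begin{itemize}
\item Each nearest-neighbour bond rings at rate $1$. Its two balls are then exchanged, unless the tracer is at an endpoint.
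\item For each $z\in\mathcal N$, at rate $q(z)$, the tracer \underline{inspects} the ball at $X_t+z$. They exchange places if the value is $0$.
\end{itemize}
We write $\PP$ for the law of the process and $N_t$ for the number of tracer jumps up to time $t$. The configuration $\eta_t\in\{0,1\}^{\ZZ^2}$ counts the tracer as a particle. The \underline{environment} is the Markov process $\xi_t(y)=\eta_t(X_t+y)$, $y\neq0$.
\end{definition}

\subsection{Motivation: the Slow-down Problem}

For a ballistic walk in a static random environment, velocities between $0$ and the typical one can have subexponential probability. The orders of decay in one dimension were found in \cite{DPZ}, a sharp constant in \cite{PPZ}, and bounds in higher dimension in \cite{Sz}. Avena, den Hollander and Redig \cite{AHR} showed that the phenomenon persists in a conservative dynamic environment: a walk on the one-dimensional SSEP can be slowed down by a traffic jam at zero exponential cost. This leads to the problem of finding the true speed and rate function of a slow-down caused by exclusion dynamics.

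The driven tracer adds a difficulty, because it pushes its environment out of equilibrium. Landim, Olla and Volchan \cite{LOV} proved that it moves on the scale $\sqrt t$ on the line. Loulakis \cite{Lo} proved the Einstein relation in dimension at least three. We refer to \cite{Wa} for the question of ballisticity. For the undriven tracer on the line, large deviations were obtained in \cite{SV,IMS}. Those works use the ordering of the particles, which is lost in the plane.

The closest earlier result concerns a fixed site. Chang, Landim and Lee \cite{CLL} proved the large deviation principle at speed $t/\log t$ for the occupation time of the origin in the planar SSEP in equilibrium. Our constant is their cost of a fully occupied origin, in our normalization of time. It also appears in the physical calculation \cite{MVK} for a static target. We know of no earlier sharp slow-down result for a driven tracer, or for a walk on the exclusion process.

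\subsection{Logarithmic Jams and Large Deviations of the Velocity}

Write a density profile as $\sin^2\varphi$. Holding it stationary costs $\int|\nabla\varphi|^2dx$ per unit time. To block the tracer we need $\varphi=\pi/2$ near it. At distance $\sqrt t$ we need $\varphi=\varphi_0:=\arcsin\sqrt\rho$, since changing the density on that scale has a cost of order $t$. In the variable $s$ defined by $|x|=t^{s/2}$, a radial profile has cost
\[
\frac{4\pi}{\log t}\int_0^1\varphi'(s)^2ds
\]
per unit time. The minimizer is linear in $s$, and its cost is $I(\rho)/\log t$, where
\begin{equation}\label{eq:I}
I(\rho):=4\pi\theta_*^2,\qquad \theta_*:=\frac\pi2-\varphi_0=\arccos\sqrt\rho .
\end{equation}
We call this profile a logarithmic jam. A tracer that is jammed for a time $(1-a)t$ and otherwise moves normally has velocity $av$.

The same spreading over logarithmically many scales underlies the vortices of \cite{BDL} and the winding-number estimates of Qi \cite{Qi}. We take three ideas from \cite{Qi}:
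\begin{itemize}
\item a replacement lemma proved scale by scale;
\item a covering whose entropy is negligible at the reduced speed;
\item a singular tilt whose linear terms cancel, leaving a quadratic term to be averaged.
\end{itemize}

Two new problems arise. First, the centre of the singularity is random and can move. We therefore replace the logarithmic radius by a heat potential of the tracer's path. Second, the field supplies an energy of order $t$, far more than the cost we want to measure. We must show that this energy cannot sustain a cheaper way of delaying the tracer. We do so with a relative entropy estimate that can be restarted out of equilibrium.

\textit{Organization of the paper.} Section \ref{sec:main} contains the results and the main intermediate statements. Sections \ref{sec:repl} and \ref{sec:jam} bound the probability of a moving jam. Section \ref{sec:ldp} deduces the theorems, using the entropy estimate of Section \ref{sec:entropy} and the classification of velocities in Section \ref{sec:velocity}.

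\section{Main Results}\label{sec:main}

We write $\nu_a$ for the Bernoulli product measure with density or profile $a$. The configuration $\eta^b$ is $\eta$ with its values exchanged across the bond $b$, and the SSEP generator is $\LS f(\eta)=\sum_b(f(\eta^b)-f(\eta))$. For a function $h$ of the sites, put
\[
\cE(h)=\sum_{b=\{x,y\}}(h_y-h_x)^2,\qquad \Delta h_x=\sum_{z\in\mathcal N}(h_{x+z}-h_x).
\]
Let $P_u=e^{u\Delta}$, with kernel $p_u$. We have $p_u(x)\le p_u(0)$, and $p_u(0)$ is decreasing and asymptotic to $(4\pi u)^{-1}$. For $u\ge1$ we use the standard bounds
\begin{equation}\label{eq:heat}
\|\nabla p_u\|_1\le Cu^{-1/2},\quad \|\nabla p_u\|_2\le Cu^{-1},\quad \|\nabla p_u\|_\infty\le Cu^{-3/2},\quad \|\Delta p_u\|_\infty+\|\nabla\Delta p_u\|_2\le Cu^{-2}.
\end{equation}
Relative entropy is denoted by $\HH$. The entropy inequalities \cite[Appendix 1]{KL} are
\begin{equation}\label{eq:entropy}
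\EE_\QQ[U]\le\HH(\QQ|\PP)+\log\EE[e^U],\qquad \QQ[A]\le\frac{\HH(\QQ|\PP)+\log2}{\log(1/\PP[A])}.
\end{equation}
Constants $c,C$ may depend on the parameters of the model. Further dependence is shown by subscripts.

\subsection{Statement of Main Results}

\begin{theorem}\label{th:main}
\textup{\textbf{[Slow-down Large Deviation Principle]}} In the setting of Definition \ref{def:model}, there is $v\in\mathbb R^2$ with $\E\cdot v>0$ such that $X_t/t$ satisfies the large deviation principle with speed $t/\log t$ and good rate function
\[
\mathcal I(u)=\begin{cases}4\pi(1-a)\arccos^2\sqrt\rho,&u=av,\quad 0\le a\le1,\\ +\infty,&\text{otherwise.}\end{cases}
\]
Moreover, for every $\delta>0$,
\begin{equation}\label{eq:off}
\limsup_{t\to\infty}\frac1t\log\PP\big[\operatorname{dist}(X_t/t,[0,v])\ge\delta\big]<0 .
\end{equation}
\end{theorem}

The vector $v$ is the almost sure limit of $X_t/t$. We construct it in Section \ref{sec:velocity}, and we have no formula for it. The theorem shows that the velocities of zero exponential cost are exactly those of the segment $[0,v]$.

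\begin{theorem}\label{th:trap}
\textup{\textbf{[Survival among Exclusion Traps]}} Let $\sigma_s$ be the stationary SSEP on $\ZZ^2$ with density $\varrho\in(0,1)$. Let $Y$ be an independent simple symmetric random walk with any jump rate $\kappa\geq0$. For every killing rate $\gamma\in(0,\infty]$,
\[
\lim_{t\to\infty}\frac{\log t}{t}\log\EE\Big[\exp\Big(-\gamma\int_0^t\sigma_s(Y_s)ds\Big)\Big]=-4\pi\arcsin^2\sqrt\varrho .
\]
\end{theorem}

The case $\kappa=0$ is the setting of \cite{CLL,MVK}. The new statement is that the motion of the walk does not change the constant. For independent traps this was proved in \cite{DGRS}, using the Pascal principle of \cite{MOBC}.

\subsection{Proof Strategy: Moving Singularities and Limit States}

\underline{\textit{The cost of a jam.}} This part of the proof applies to a general moving observer.

\begin{definition}
A \underline{probe} is an adapted pair $(X_s,\eta_s)$ with the following properties, for some constant $C_*$.
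\begin{itemize}
\item $X$ starts at $0$ and makes nearest-neighbour jumps with total intensity at most $C_*$.
\item $\eta$ evolves by exchanges across bonds $b$, with intensities in $[0,C_*]$ that equal $1$ unless $X_s\in b$.
\item The law of $\eta_0$ is at most $\rho^{-1}\nu_\rho$.
\end{itemize}
The density seen by the probe at scale $\sqrt\tau$ is $m_\tau(s):=(P_\tau\eta_s)(X_s)$.
\end{definition}

The driven tracer is a probe with $C_*=1+\sum_zq(z)$, and $m_\tau(s)$ is then a continuous function $m_\tau(\xi_s)$ of the environment. Fix $R_0$ such that a Poisson variable of mean $C_*t$ exceeds $R_0t$ with probability at most $e^{-t}$. Thus $\PP[N_t>R_0t]\le e^{-t}$ for every probe.

\begin{lemma}\label{lem:repl}
\textup{\textbf{[Multi-scale Replacement]}} For every probe there is $\tau_0$ with the following property. For $\tau\ge\tau_0$ and large $t$, there is a deterministic $T\in[(\log t)^4,(\log t)^8]$ such that
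\[
\PP\Big[\int_0^t|m_\tau(s)-m_T(s)|ds>\frac{2t}{\log\tau}\Big]\le\exp\Big(-\frac{ct}{(\log\log t)^3}\Big).
\]
\end{lemma}

\begin{proposition}\label{prop:jam}
\textup{\textbf{[Cost of a Moving Jam]}} For each $I'\in(0,I(\rho))$ there is $\delta>0$ such that, for every probe, every $\tau\ge\tau_0$, all times $t_n\to\infty$ and all probability measures $\QQ_n$,
\[
\liminf_n\frac{\log t_n}{t_n}\HH(\QQ_n|\PP)\ge I'\Big(\liminf_n\frac1{t_n}\int_0^{t_n}\QQ_n[m_\tau(s)>1-\delta]ds-\frac{2}{\delta\log\tau}\Big).
\]
\end{proposition}

\underline{\textit{Jams are the only cheap deviation.}} We return to the driven tracer and examine what it can do under a change of measure of subexponential cost.

\begin{definition}
A sequence $(t_n,\QQ_n)$ with $t_n\to\infty$ is \underline{admissible} if $\HH(\QQ_n|\PP)=o(t_n)$. A \underline{limit state} is a weak subsequential limit $\mu$ of $t_n^{-1}\int_0^{t_n}\QQ_n[\xi_s\in\cdot\,]ds$ for an admissible sequence.
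\end{definition}

We write $\PP_\mu$ for the original dynamics with $\xi_0\sim\mu$. For finite $\Lambda\subset\ZZ^2\setminus\{0\}$, let $\mu_\Lambda$ be the marginal of $\mu$, and set
\[
\cD_\Lambda(\mu)=\frac12\sum_{b\subset\Lambda}\sum_\xi\Big(\sqrt{\mu_\Lambda(\xi^b)}-\sqrt{\mu_\Lambda(\xi)}\Big)^2 .
\]
The next proposition says that the tracer cannot keep jumping without advancing along the field.

\begin{proposition}\label{prop:second}
There is $\beta>0$ such that every probability measure $\mu$ with $\sup_\Lambda\cD_\Lambda(\mu)<\infty$ satisfies
\[
\lim_{S\to\infty}\frac1S\,\EE_\mu\big[(\beta N_S-\E\cdot X_S)^+\big]=0 .
\]
\end{proposition}

Let $\full$ denote the environment with no holes.

\begin{proposition}\label{prop:dich}
There is $v$ with $\E\cdot v>0$ such that $X_t/t\to v$ almost surely under $\PP$, and every limit state $\mu$ satisfies
\[
\EE_\mu[X_1]=\big(1-\mu(\full)\big)v,\qquad \mu(\full)=\PP_\mu[\text{the tracer never jumps}].
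\]
\end{proposition}

\section{Proof of the Multi-scale Replacement Lemma \ref{lem:repl}}\label{sec:repl}

\textbf{Step 1: Sample the path.} Let $3\le\sigma\le t$. For an offset $u\in[0,\sigma)$, put $s_k=u+k\sigma$, for those $k\ge0$ with $s_k\le t$. Jensen's inequality gives, for any bounded process $A$,
\begin{equation}\label{eq:offset}
\exp\Big(\int_0^tA_sds\Big)\le\frac1\sigma\int_0^\sigma\exp\Big(\sigma\sum_kA_{s_k}\Big)du .
\end{equation}
On $\{N_t\le R_0t\}$, the sequence $(X_{s_k})_k$ belongs to the set $\Gamma_\sigma$ of sequences $(\gamma_k)$ with $|\gamma_0|_1+\sum_{k\geq1}|\gamma_k-\gamma_{k-1}|_1\le R_0t$. We shall also make one binary choice for each $k$. The total number of possibilities is at most
\begin{equation}\label{eq:count}
2^{t/\sigma+1}\#\Gamma_\sigma\le e^{R_0t/\sigma}\Big(2\sum_xe^{-|x|_1/\sigma}\Big)^{t/\sigma+1}\le\exp(Ct\sigma^{-1/2}).
\end{equation}

\textbf{Step 2: Backward heat potentials.} For summable functions $g_k$, let
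\begin{equation}\label{eq:potential}
H_s=\sum_{k:\,s_k\ge s}P_{s_k-s}\,g_k .
\end{equation}
Between sampling times, $\partial_sH=-\Delta H$, so $\partial_s\|H_s\|_2^2=2\cE(H_s)$. At time $s_k$ the squared norm drops by at most $2\langle H_{s_k},g_k\rangle$. It vanishes after time $t$. Hence
\begin{equation}\label{eq:energy}
\|H_0\|_2^2+2\int_0^t\cE(H_s)ds\le2\sup_s\|H_s\|_\infty\sum_k\|g_k\|_1 .
\end{equation}

\textbf{Step 3: Compare the scales $\sigma$ and $\sigma^2$.} Fix $(\gamma_k)$ and a sequence of signs, and take $g_k=\pm\sigma(p_\sigma-p_{\sigma^2})(\cdot-\gamma_k)$. Each $g_k$ has sum zero, and $\sum_k\|g_k\|_1\le4t$. By \eqref{eq:heat},
\[
\|H_s\|_\infty\le C\sum_{j\ge1}\min\Big(\frac1j,\frac\sigma{j^2}\Big)\le C\log\sigma,\qquad \|\nabla H_s\|_\infty\le C\sigma\sum_{j\ge1}(j\sigma)^{-3/2}\le C\sigma^{-1/2}.
\]
Consider
\[
Z_s=\sum_{k:\,s_k<s}\langle g_k,\eta_{s_k}-\rho\rangle+\langle H_s,\eta_s-\rho\rangle .
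\]
It almost surely has no jump at the sampling times, and its final value is $\sum_k\langle g_k,\eta_{s_k}\rangle$. The term $\LS\langle H_s,\eta\rangle=\langle\Delta H_s,\eta\rangle$ cancels the time derivative. Only four bonds have an intensity different from $1$. So for $\alpha\in[0,1]$ the drift of $e^{\alpha Z_s}$ is at most
\[
\big(C\alpha^2\cE(H_s)+C\sigma^{-1/2}\big)e^{\alpha Z_s}.
\]
Hoeffding's lemma gives $\EE e^{\alpha Z_0}\le\rho^{-1}\exp(\alpha^2\|H_0\|_2^2/8)$. We apply \eqref{eq:energy}, sum over paths and signs by \eqref{eq:count}, and use \eqref{eq:offset}. The result is
\[
\EE\Big[\one_{\{N_t\le R_0t\}}\exp\Big(\alpha\int_0^t|m_\sigma-m_{\sigma^2}|ds\Big)\Big]\le\exp\big(C_1t(\alpha^2\log\sigma+\sigma^{-1/2})\big).
\]
Take $\alpha=(2C_1\log^2\sigma)^{-1}$. If $\tau_0$ is large and $\sigma\ge\tau_0$, Markov's inequality yields
\begin{equation}\label{eq:onescale}
\PP\Big[\int_0^t|m_\sigma-m_{\sigma^2}|ds>\frac t{\log\sigma}\Big]\le2\exp\Big(-\frac{ct}{\log^3\sigma}\Big).
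\end{equation}

\textbf{Step 4: Sum over the scales.} Put $\sigma_j=\tau^{2^j}$, and let $T$ be the first $\sigma_j$ that is at least $(\log t)^4$. For large $t$ we have $T\le(\log t)^8$, and at most $\log\log t$ scales precede $T$. Since $\sum_{j\geq0}1/\log\sigma_j=2/\log\tau$, a union bound in \eqref{eq:onescale} proves the lemma. \qed

\section{Upper Bound for a Moving Jam via Cancellation}\label{sec:jam}

\subsection{A Corrector for the Quadratic Term}

We use the one-block estimate in the following pointwise form.

\begin{lemma}\label{lem:corrector}
For $\eps>0$ and $z\in\{e_1,e_2\}$ there are local functions $g_1^z,g_2^z$ such that
\[
(\eta_0-a)(\eta_z-a)\ge\LS(g_1^z-ag_2^z)(\eta)-\eps\qquad\text{for all $\eta$ and all $a\in[0,1]$.}
\]
\end{lemma}

\begin{proof}
The invariant measures of SSEP on $\ZZ^2$ are the mixtures of the measures $\nu_a$, and local functions form a core for $\LS$ \cite[Chapters I and VIII]{Li}. Let $\psi$ be local with $|\nu_a[\psi]|\le\eps/4$ for all $a$. Weak limits of time-averaged laws are invariant, whatever the starting configurations. Therefore
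\[
\limsup_{U\to\infty}\Big\|\frac1U\int_0^Ue^{s\LS}\psi\,ds\Big\|_\infty\le\frac\eps4 .
\]
This average equals $\psi-\LS g$ with $g=-\int_0^U(1-s/U)e^{s\LS}\psi\,ds$. By the core property there is a local $g$ with $\|\psi-\LS g\|_\infty\le\eps/2$.

Let $\bar\eta$ be the mean of $\eta$ over a large square. Apply this to $\psi_1=\eta_0\eta_z-\bar\eta^2$ and $\psi_2=\eta_0+\eta_z-2\bar\eta$, and use the identity
\[
(\eta_0-a)(\eta_z-a)=(\bar\eta-a)^2+\psi_1-a\psi_2 .\qedhere
\]
\end{proof}

\subsection{A Logarithmic Variable with a Moving Centre}

Let $T\in[(\log t)^4,(\log t)^8]$, and use the sampling times $s_k$ of Section \ref{sec:repl} with $\sigma=T$. Set
\[
G=T\sum_{1\le j\le t/T+1}p_{jT}(0)=\frac{1+o(1)}{4\pi}\log t .
\]

\begin{lemma}\label{lem:tilt}
For $\theta\in(0,\theta_*)$ there is $B_\theta<\infty$ such that, for every probe,
\[
\log\EE\exp\Big(\frac{\theta T}G\sum_{k\in J}\Big[\theta-B_\theta\big(1-P_T\eta_{s_k}(\gamma_k)\big)\Big]\Big)\le o\Big(\frac t{\log t}\Big).
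\]
The bound is uniform in $T$, the offset, the set of indices $J$ and the deterministic sites $\gamma_k$.
\end{lemma}

\begin{proof}
In this proof all constants may depend on $\theta$.

\textit{Step 1: The potential.} Let $V_s$ be the potential \eqref{eq:potential} of
\[
g_k=\one_{\{k\in J\}}\,\frac{\theta T}G\,p_T(\cdot-\gamma_k).
\]
For a fixed centre, $V/\theta$ plays the role of the logarithmic variable of \cite{Qi}. For an arbitrary path we still have $0\le V\le\theta$, because $p_u(x)\le p_u(0)$. This is also the inequality behind the Pascal principle \cite{MOBC,DGRS}. From \eqref{eq:heat} and \eqref{eq:energy},
\begin{equation}\label{eq:V}
\|\nabla V_s\|_\infty\le\frac C{\sqrt T},\quad \cE(V_s)\le C,\quad \|\Delta V_s\|_\infty+\|\nabla\Delta V_s\|_2\le\frac CT,\quad \int_0^t\cE(V_s)ds\le\frac{Ct}G .
\end{equation}

\textit{Step 2: Cancellation of the linear terms.} For $i\in\{0,1\}$ and $V\in[0,\theta]$, define
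\[
F(i,V)=i\log\frac{\sin(\varphi_0+V)}{\sin\varphi_0}+(1-i)\log\frac{\cos(\varphi_0+V)}{\cos\varphi_0}+\frac{V^2}2,\qquad \Phi_s(\eta)=\sum_yF(\eta_y,V_s(y)).
\]
The function $F$ is smooth in $V$, since $\varphi_0+\theta<\pi/2$. Put $a=\sin^2(\varphi_0+V)$ and $\omega(i,V)=(i-a)/\sqrt{a(1-a)}$. Differentiation gives
\[
\partial_VF=\omega+V,\qquad \partial_V^2F=-\omega^2 .
\]
For a bond $b=\{x,y\}$, let $d_b=V_s(y)-V_s(x)$. Let $a_b,\omega_x,\omega_y$ be the values of $a$, $\omega(\eta_x,\cdot)$, $\omega(\eta_y,\cdot)$ at the midpoint $(V_s(x)+V_s(y))/2$. Between sampling times, summation by parts and Taylor expansion give
\begin{align*}
\partial_s\Phi_s&=\sum_bd_b\big[\partial_VF(\eta_y,V_s(y))-\partial_VF(\eta_x,V_s(x))\big]\\
&=\sum_b\Big[d_b(\omega_y-\omega_x)-\frac{d_b^2}2(\omega_x^2+\omega_y^2)+O(|d_b|^3)\Big],\\
e^{\Phi_s(\eta^b)-\Phi_s(\eta)}-1&=d_b(\omega_x-\omega_y)+\frac{d_b^2}2(\omega_x-\omega_y)^2+O(|d_b|^3).
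\end{align*}
Adding these and using \eqref{eq:V}, we obtain
\begin{equation}\label{eq:cancel}
e^{-\Phi_s}(\partial_s+\LS)e^{\Phi_s}=-\sum_bd_b^2\,\omega_x\omega_y+O(T^{-1/2}).
\end{equation}

\textit{Step 3: The quadratic term.} Fix $\eps>0$, take the functions of Lemma \ref{lem:corrector}, and put
\[
K_s(\eta)=\sum_{z\in\{e_1,e_2\}}\ \sum_{b=\{x,x+z\}}\frac{d_b^2}{a_b(1-a_b)}\,(g_1^z-a_bg_2^z)(\eta_{x+\cdot}).
\]
Then $\LS K_s-\sum_bd_b^2\omega_x\omega_y\le C\eps\,\cE(V_s)$. By \eqref{eq:V},
\[
|K_s|+\sum_b|K_s(\eta^b)-K_s(\eta)|\le C_\eps,\qquad |\partial_sK_s|+\sup_b|K_s(\eta^b)-K_s(\eta)|\le C_\eps/T .
\]
Adding $K_s$ to $\Phi_s$ therefore adds $\LS K_s+O_\eps(T^{-1/2})$ to \eqref{eq:cancel}. The four bonds at the probe contribute another $O_\eps(T^{-1/2})$. Thus, between sampling times, the drift of $e^{\Phi_s+K_s}$ is at most
\[
\big(C\eps\,\cE(V_s)+C_\eps T^{-1/2}\big)e^{\Phi_s+K_s}.
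\]
Let $D=\sum_k(\Phi_{s_k}-\Phi_{s_k+})(\eta_{s_k})$ be the total drop of $\Phi$ at the sampling times. The jumps of $K$ at these times sum to $O_\eps(t/T)$, and both $\Phi$ and $K$ vanish after time $t$. The corresponding exponential supermartingale gives
\begin{equation}\label{eq:drop}
\EE e^D\le\exp\big(C\eps t/G+C_\eps tT^{-1/2}\big)\,\EE e^{\Phi_0}.
\end{equation}

\textit{Step 4: The initial value and the drops.} For a $\mathrm{Bern}(\rho)$ variable $i$,
\[
\EE e^{F(i,V)}=e^{V^2/2}\cos V\le1 .
\]
Hence $\EE e^{\Phi_0}\le1/\rho$. Next, $\partial_VF(1,V)=\cot(\varphi_0+V)+V$ is decreasing, so it is at least $\theta$ on $[0,\theta]$. It follows that $\partial_VF(i,V)\ge\theta-B_\theta(1-i)$, with $B_\theta=\theta+\tan(\varphi_0+\theta)$. At time $s_k$ the potential decreases by $g_k\ge0$. Therefore
\[
D\ge\sum_k\sum_yg_k(y)\big[\theta-B_\theta(1-\eta_{s_k}(y))\big],
\]
which is the exponent in the lemma. In \eqref{eq:drop} we have $T^{-1/2}\le(\log t)^{-2}$, and $\eps$ is arbitrary.
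\end{proof}

\subsection{Proof of Proposition \ref{prop:jam}}

Choose $\theta<\theta_*$ and $\delta>0$ with $I'<4\pi\theta(\theta-2B_\theta\delta)$. Take $T$ from Lemma \ref{lem:repl}, and let
\[
\mathcal T=\one_{\{N_t\le R_0t\}}\int_0^t\one_{\{m_T(s)>1-2\delta\}}ds .
\]
Apply \eqref{eq:offset}. For each offset, sum the bound of Lemma \ref{lem:tilt} over the possible values of $\gamma_k=X_{s_k}$ and of $J=\{k:m_T(s_k)>1-2\delta\}$. By \eqref{eq:count} there are at most $\exp(Ct/\log^2t)$ of them. Hence
\[
\log\EE\exp(I'\mathcal T/\log t)\le o(t/\log t).
\]
At $t=t_n$, \eqref{eq:entropy} then gives $\HH(\QQ_n|\PP)\ge I'\EE_{\QQ_n}[\mathcal T]/\log t-o(t/\log t)$.

Pass to a subsequence attaining the lower limit on the left of the proposition, which we may assume finite. By \eqref{eq:entropy}, the event in Lemma \ref{lem:repl} and the event $\{N_t>R_0t\}$ have $\QQ_n$-probability tending to zero. Outside them,
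\[
\mathcal T\ge\int_0^t\one_{\{m_\tau(s)>1-\delta\}}ds-\frac{2t}{\delta\log\tau}.
\]
This proves the proposition. \qed

\section{Matching Large Deviation Bounds}\label{sec:ldp}

\subsection{Properties of Limit States}

Call a family $(M_t)_{t\geq1}$ \emph{negligible} if $\log\EE e^{\alpha M_t}\le C\alpha^2t$ for all $|\alpha|\le1$. Apply \eqref{eq:entropy} to $\pm\alpha M_{t_n}$ and let $\alpha\downarrow0$. This shows that $\EE_{\QQ_n}[M_{t_n}]=o(t_n)$ for every admissible sequence. We use two examples.
\begin{enumerate}
\item[(a)] A compensated sum of bounded jumps is negligible if its predictable quadratic variation grows at a bounded rate.
\item[(b)] Fix $S$. Let $A_s$ be uniformly bounded, measurable at time $s+S$, and centred given the past at time $s$. Then $\int_0^tA_sds$ is negligible, by \eqref{eq:offset} with $\sigma=S$ and the Azuma--Hoeffding bound.
\end{enumerate}

\begin{lemma}\label{lem:limit}
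Let $\mu$ be a limit state. Along the subsequence defining it, the following hold.
\begin{enumerate}
\item[(i)] $\mu$ is stationary for the environment process.
\item[(ii)] $\EE_{\QQ_n}[X_{t_n}]/t_n\to\EE_\mu[X_1]$. For every bounded measurable function $\Psi$ of a path on a finite interval $[0,S]$,
\[
\frac1{t_n}\int_0^{t_n}\EE_{\QQ_n}\big[\Psi(X_{s+\cdot}-X_s)\big]ds\to\EE_\mu[\Psi(X)].
\]
\item[(iii)] $\sup_\Lambda\cD_\Lambda(\mu)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many balls are inspected in finite time. Coupling by the same clocks therefore shows that $\EE_\xi[\Psi(X)]$ is continuous in $\xi$. The same holds for $\EE_\xi[f(\xi_S)]$ when $f$ is local. Apply (b) to
\[
f(\xi_{s+S})-\EE_{\xi_s}[f(\xi_S)]\qquad\text{and}\qquad\Psi(X_{s+\cdot}-X_s)-\EE_{\xi_s}[\Psi(X)].
\]
Apply (a) to the coordinates of $X_t-\int_0^t\sum_zzq(z)(1-\xi_s(z))ds$. This proves (i) and (ii).

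On $L^2(\nu_\rho)$, the generator of $\xi$ is the sum of the symmetric exchange generator and an operator of norm at most $C_0=2\sum_zq(z)$. Let $L_\Lambda$ be the exchange generator of the bonds in $\Lambda$. For $h>0$ on $\{0,1\}^\Lambda$, put $U=-L_\Lambda h/h$. The elementary inequality
\[
(h-h')\Big(\frac{f^2}h-\frac{f'^2}{h'}\Big)\le(f-f')^2
\]
gives $\nu_\rho[Uf^2]\le-\nu_\rho[fL_\Lambda f]$ for all $f$. By the Feynman--Kac formula, $\EE\exp\int_0^tU(\xi_s)ds\le e^{C_0t}$. Then \eqref{eq:entropy} gives $\mu[U]\le C_0$. Take $h=\sqrt{\mu_\Lambda}+\eps$ and let $\eps\downarrow0$ to obtain $\cD_\Lambda(\mu)\le C_0$.
\end{proof}

\subsection{Construction of a Static Jam}

The next bound uses the logarithmic profile of \cite{CLL,MVK}.

\begin{lemma}\label{lem:static}
For the stationary SSEP of density $\rho$, the probability that all sites with $|x|\le\log t$ remain occupied during $[0,t]$ is at least $\exp(-(I(\rho)+o(1))t/\log t)$. The same lower bound holds for $\PP[N_t=0]$.
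\end{lemma}

\begin{proof}
Let $r=\log t$ and $R=\sqrt t/\log t$. Let $h_x$ equal $1$ for $|x|\le r$, $0$ for $|x|\ge R$, and $\log(R/|x|)/\log(R/r)$ in between. Then $\cE(h)=(4\pi+o(1))/\log t$. Put $\phi_x=\varphi_0+\theta_*h_x$ and
\[
\psi(\eta)=\prod_x\Big(\eta_x\frac{\sin\phi_x}{\sin\varphi_0}+(1-\eta_x)\frac{\cos\phi_x}{\cos\varphi_0}\Big).
\]
This function vanishes unless the disk of radius $r$ is full. Direct calculation gives
\[
\nu_\rho[\psi^2]=1,\qquad 0\le\psi\le e^{CR^2},\qquad -\nu_\rho[\psi\LS\psi]=\sum_{b=\{x,y\}}\sin^2(\phi_x-\phi_y)\le\theta_*^2\cE(h).
\]
Let $\mathcal P_t$ be the self-adjoint semigroup killed when the disk contains a hole. By positivity, and by Jensen's inequality for the spectral measure of $\psi$,
\[
\nu_\rho[\mathcal P_t1]\ge\|\psi\|_\infty^{-2}\,\nu_\rho[\psi\mathcal P_t\psi]\ge\exp\big(-2CR^2-t\theta_*^2\cE(h)\big).
\]
This is the first claim. While the disk is full, a tracer at the origin cannot jump and $\eta$ evolves as SSEP. This gives the second.
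\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Let $(t_n,\QQ_n)$ be admissible, and pass to a subsequence with limit state $\mu$. The set $\{m_\tau>1-\delta\}$ is open and contains $\full$. Let $\tau\to\infty$ and then $I'\uparrow I(\rho)$ in Proposition \ref{prop:jam}. Together with Lemma \ref{lem:limit} and Proposition \ref{prop:dich}, this gives
\begin{equation}\label{eq:key}
\frac{\EE_{\QQ_n}[X_{t_n}]}{t_n}\to\big(1-\mu(\full)\big)v,\qquad \liminf_n\frac{\log t_n}{t_n}\HH(\QQ_n|\PP)\ge\mu(\full)\,I(\rho).
\end{equation}
We apply this to conditional laws $\PP[\,\cdot\,|A]$, whose entropy is $-\log\PP[A]$.

\textit{Step 1: Upper bound.} Let $B$ be a closed ball, and suppose that $\log\PP[X_{t_n}/t_n\in B]=o(t_n)$ along some sequence. The conditional laws are then admissible. Since $B$ is closed and convex, \eqref{eq:key} shows that it contains the point $(1-\mu(\full))v$. Thus a ball disjoint from $[0,v]$ has exponentially small probability. The second part of \eqref{eq:key} gives, for every closed ball,
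\[
\limsup_{t\to\infty}\frac{\log t}t\log\PP[X_t/t\in B]\le-\inf_B\mathcal I .
\]
We have $\PP[|X_t|>R_0t]\le e^{-t}$, and $\mathcal I$ is lower semicontinuous. Finite coverings now give \eqref{eq:off} and the upper bound for closed sets.

\textit{Step 2: Lower bound.} The case $a=1$ follows from $X_t/t\to v$. Let $a\in[0,1)$ and $A_t=\{N_{(1-a)t}=0\}$. By Lemma \ref{lem:static},
\begin{equation}\label{eq:At}
-\log\PP[A_t]\le\big((1-a)I(\rho)+o(1)\big)\frac t{\log t}.
\end{equation}
It suffices to prove that $X_t/t\to av$ in probability given $A_t$. Suppose not. Then there are $z\in\mathcal N$, $\delta>0$ and $t_n\to\infty$ such that the event $\{z\cdot(X_{t_n}/t_n-av)\ge\delta\}$ has conditional probability at least $\delta$. Let $\QQ_n$ be $\PP$ conditioned on this event and on $A_{t_n}$. Its entropy still obeys the bound \eqref{eq:At}. So \eqref{eq:key} gives $\mu(\full)\le1-a$.

On the other hand, Lemma \ref{lem:limit}(ii) gives $\PP_\mu[N_S=0]\ge1-a$ for every $S$. By Proposition \ref{prop:dich}, $\mu(\full)\ge1-a$. Hence $\EE_{\QQ_n}[X_{t_n}]/t_n\to av$, which contradicts the definition of $\QQ_n$. \qed

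\subsection{Proof of Theorem \ref{th:trap}}

Put $\eta=1-\sigma$ and $\rho=1-\varrho$. Then $(Y,\eta)$ is a probe, and $I(\rho)=4\pi\arcsin^2\sqrt\varrho$. Write $\mathcal Z_t$ for the expectation in the theorem. The walk stays in the disk of radius $\log t$ with probability at least $c\exp(-Ct/\log^2t)$. Lemma \ref{lem:static} therefore gives the lower bound on $\mathcal Z_t$.

For the upper bound we may assume $\gamma<\infty$. Let $\QQ_t$ have density $\mathcal Z_t^{-1}\exp(-\gamma\int_0^t\sigma_s(Y_s)ds)$. Then
\[
\HH(\QQ_t|\PP)+\gamma\,\EE_{\QQ_t}\int_0^t\sigma_s(Y_s)ds=-\log\mathcal Z_t=O(t/\log t).
\]
Consider any limit of the time-averaged laws of $\eta_s(Y_s+\cdot)$ under $\QQ_t$. It is stationary, by the proof of Lemma \ref{lem:limit}(i). By the last display it has no hole at the origin. Any hole has positive probability of being at the walker's position one unit of time later, so the limit has no holes at all. Proposition \ref{prop:jam} now gives $-\log\mathcal Z_t\ge\HH(\QQ_t|\PP)\ge(I(\rho)-o(1))t/\log t$. \qed

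\section{Relative Entropy and the Drift along the Field}\label{sec:entropy}

This section proves Proposition \ref{prop:second}. Write $Z_S=\beta N_S-\E\cdot X_S$.

\subsection{An Exponential Estimate from Local Equilibrium}

We run the dynamics on a discrete torus $\TT$, where $X_S$ means the sum of the tracer's jumps. Under $\PP^\TT_\fu$ the initial values are independent with profile $\fu$. Put $\fu_s=P_s\fu$.

\begin{lemma}\label{lem:local}
There is $\beta>0$, depending only on $q$, with the following property. For $\delta,\eps>0$, every sufficiently large torus and every profile $\fu:\TT\to[\delta,1-\delta]$,
\[
\log\EE^\TT_\fu[e^{Z_S}]\le\log\frac{|\TT|}\delta+\int_0^S\Big(\eps\,\cE(\fu_s)+C_{\delta,\eps}\frac{1+\cE(\fu_s)}{\sqrt{1+s}}\Big)ds .
\]
\end{lemma}

\begin{proof}
On the set of pairs $(x,\eta)$ with $\eta_x=1$, define the measure $\pi_s(x,\eta)=\nu_{\fu_s}(\eta)$. Let $f_s$ be the density with respect to $\pi_s$ of the law of the process at time $s$, weighted by $e^{Z_s}$. Norms below are in $L^2(\pi_s)$. We have
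\[
\|f_0\|^2\le1/\delta,\qquad \EE^\TT_\fu[e^{Z_S}]\le|\TT|^{1/2}\|f_S\| .
\]
So it suffices to bound the growth rate of $\|f_s\|^2$. We omit the index $s$. Put $r=\|\nabla\fu\|_\infty$, which is at most $C(1+s)^{-1/2}$ by \eqref{eq:heat}. A superscript $b$ denotes evaluation at $\eta^b$. Set
\[
D_b=\pi[\one_{\{x\notin b\}}(f^b-f)^2],\qquad D=\sum_bD_b,\qquad a_y=\|(1-\eta_{x+y})f\| .
\]

\textit{Step 1: The adjoint identity.} Let $\omega_y=(\eta_y-\fu_y)/(\fu_y(1-\fu_y))$. For $b=\{y,y'\}$ let $d_b=\fu_{y'}-\fu_y$. Then
\[
\frac{\pi^b}\pi=(1+d_b\omega_y)(1-d_b\omega_{y'}),\qquad \partial_s\log\pi=\sum_bd_b(\omega_y-\omega_{y'}).
\]
The linear terms cancel exactly, as in the versions \cite{JM,Qi} of Yau's method \cite{Y91}:
\[
\sum_b\Big(\frac{\pi^b}\pi-1\Big)-\partial_s\log\pi=-\sum_bd_b^2\,\omega_y\omega_{y'}=:\mathcal Y .
\]
Let $A$ be the generator in which the off-diagonal term of a tracer jump $z$ is multiplied by $e^{\beta-\E\cdot z}$. Then $\partial_s\|f\|^2=2\pi[fAf]-\pi[f^2\partial_s\log\pi]$. For the exchanges, use $2f(f^b-f)=(f^b)^2-f^2-(f^b-f)^2$. For the tracer jumps, use the Cauchy--Schwarz inequality, and note that a jump by $z$ leaves a hole at relative position $-z$. Since $\pi^b/\pi=1+O_\delta(r)$, we obtain
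\begin{equation}\label{eq:L2}
\partial_s\|f\|^2\le-D+\pi[\mathcal Yf^2]+2\sum_zq(z)\big(e^{\beta-\E\cdot z}a_za_{-z}-a_z^2\big)+C_\delta r\|f\|^2 .
\end{equation}

\textit{Step 2: The tracer term.} For adjacent $y,y'\ne0$, exchanging the values at $x+y$ and $x+y'$ gives $|a_y-a_{y'}|\le\sqrt D+C_\delta r\|f\|$. The four neighbours of the origin are joined by paths around it. Hence, for an absolute constant $c_0>0$,
\[
c_0\sum_{z,z'\in\mathcal N}(a_z-a_{z'})^2\le\frac D2+C_\delta r\|f\|^2 .
\]
At $\beta=0$, the tracer term in \eqref{eq:L2} equals $-\sum_z(\sqrt{q(z)}a_z-\sqrt{q(-z)}a_{-z})^2$. The quadratic form
\[
c_0\sum_{z,z'}(a_z-a_{z'})^2+\sum_z\big(\sqrt{q(z)}a_z-\sqrt{q(-z)}a_{-z}\big)^2
\]
is positive definite on $\mathbb R^4$, because $\E\ne0$. For small $\beta>0$, depending only on $q$, the tracer term is therefore at most $D/2+C_\delta r\|f\|^2$.

\textit{Step 3: The quadratic term.} Apply Lemma \ref{lem:corrector} with $a=\fu_y$ and with an accuracy depending on $\delta$ and $\eps$. This gives
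\[
\mathcal Y\le(\eps+C_\delta r)\cE(\fu)-\sum_bd_b^2\,\LS g_b ,
\]
where $g_b$ is bounded by $C_{\delta,\eps}$ and depends only on sites within distance $C_{\delta,\eps}$ of $b$. In the last sum, the exchanges touching the tracer contribute at most $C_{\delta,\eps}r^2$. For the other exchanges, a change of variables gives
\[
\big|\pi[\one_{\{x\notin b'\}}f^2(g_b^{b'}-g_b)]\big|\le C_{\delta,\eps}\big(\|f\|\sqrt{D_{b'}}+r\|f\|^2\big).
\]
Only bonds $b'$ near $b$ contribute. By Young's inequality and $\sum_bd_b^4\le r^2\cE(\fu)$,
\[
\pi[\mathcal Yf^2]\le\frac D2+\big(\eps\,\cE(\fu)+C_{\delta,\eps}\,r(1+\cE(\fu))\big)\|f\|^2 .
\]
Insert Steps 2 and 3 in \eqref{eq:L2} and integrate.
\end{proof}

\subsection{Proof of Proposition \ref{prop:second}}

We use Yau's logarithmic Sobolev inequality \cite{Y97}. If $\lambda$ is the uniform measure on configurations with a given number of particles in a square of side $\ell$, then every probability density $f$ satisfies
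\begin{equation}\label{eq:LSI}
\lambda[f\log f]\le C\ell^2\sum_b\lambda\big[(\sqrt{f^b}-\sqrt f)^2\big].
\end{equation}
The constant does not depend on $\ell$ or on the number of particles.

\textit{Step 1: Localization.} Fix small $\kappa,\delta,\eps>0$ and put $\ell=\lfloor\kappa\sqrt S\rfloor$. Let $\Lambda$ be a square tiled by squares $B$ of side $\ell$, whose sides lie at distance between $R_1S$ and $2R_1S$ from the origin. Let $\mathcal A$ be the event that, during $[0,S]$,
\begin{itemize}
\item the tracer's clocks ring at most $R_0S$ times, and
\item no chain of bonds in $\Lambda$, ringing in chronological order, leads from the boundary of $\Lambda$ to $[-R_0S-1,R_0S+1]^2$.
\end{itemize}
A given chain of $n$ bonds rings in order with probability at most $S^n/n!$. Thus $\PP[\mathcal A]\to1$ if the constant $R_1$ is large. Since $|Z_S|$ is bounded by a multiple of the number of tracer rings, $\EE_\mu[Z_S^+\one_{\mathcal A^c}]=o(S)$.

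Fix clocks in $\mathcal A$. The tracer's path is then determined by successively reading at most $R_0S$ initial values in $\Lambda$. Hence $e^{Z_S}$ is a nonnegative combination of indicators of cylinder events, each involving at most $R_0S$ sites of $\Lambda$. The path is the same on any torus containing $\Lambda$.

\textit{Step 2: Conditioning on the densities.} Let $B_0$ be the tile containing the origin. Let $a_B$ be the density of $\xi_0$ in $B$ for $B\ne B_0$, and set $a_{B_0}=1/2$. Let $\mathcal C$ be generated by these densities and by the configuration in $B_0$. Write $\lambda_{\mathcal C}$ for the uniform law on configurations in $\Lambda\setminus\{0\}$ with these data, and $\mu_{\mathcal C}$ for the conditional law under $\mu$. Tensorizing \eqref{eq:LSI} gives
\begin{equation}\label{eq:condent}
\mu\big[\HH(\mu_{\mathcal C}|\lambda_{\mathcal C})\big]\le C\ell^2\cD_{\Lambda\setminus\{0\}}(\mu)\le C_\mu\kappa^2S .
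\end{equation}

Put $\mathcal K=\sum_{B\sim B'}(a_B-a_{B'})^2$, the sum being over adjacent tiles. Two such tiles lie in a square $Q\subset\Lambda$ of four tiles. Suppose $0\notin Q$. Under a uniform law on $Q$ with a fixed number of particles, Hoeffding's inequality for sampling without replacement bounds the mean of $\exp(c\ell^2(a_B-a_{B'})^2)$ by a constant. Then \eqref{eq:entropy} and \eqref{eq:LSI} give
\[
\mu[(a_B-a_{B'})^2]\le C\ell^{-2}+C\cD_Q(\mu).
\]
Only boundedly many pairs have $0\in Q$. The squares $Q$ have bounded overlap, and taking marginals decreases each term of $\cD$. Summing over the $O(S^2/\ell^2)$ pairs, we find
\begin{equation}\label{eq:K}
\mu[\mathcal K]\le C_\mu+CS^2\ell^{-4}\le C_{\mu,\kappa}.
\end{equation}

\textit{Step 3: Comparison with a product measure.} Consider a tile with $n=\ell^2$ sites and density $a$, and a cylinder event involving $k$ of its sites. Its probability under the uniform law is at most its $\nu_a$-probability multiplied by
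\[
\min\Big\{\frac{n^k}{n(n-1)\cdots(n-k+1)},\ n+1\Big\}.
\]
The first bound comes from sampling without replacement. The second holds because $an$ is a most likely particle number under $\nu_a$. Treating $k\le n^{2/3}$ and $k>n^{2/3}$ separately, the minimum is at most $\exp(kn^{-1/3})$ for large $n$.

Define $\fu=\delta+(1-2\delta)a_B$ on $B$. Extend it by reflection to a torus $\TT$ made of four copies of $\Lambda$. Replacing $a_B$ by $\fu$ costs at most a factor $(1-2\delta)^{-1}$ per site read, and the tile $B_0$ costs at most $2^{\ell^2}$. By Step 1,
\begin{equation}\label{eq:compare}
\EE_{\lambda_{\mathcal C}}[e^{Z_S}\one_{\mathcal A}]\le\exp\big(C(\kappa^2+\delta+o(1))S\big)\,\EE^\TT_\fu[e^{Z_S}].
\end{equation}

\textit{Step 4: The energy of the profile.} Let $\fu'$ be the moving average of $\fu$ over squares of side $\ell$. Then $\cE(\fu')\le C\mathcal K$ and $\|\fu-\fu'\|_2^2\le C\ell^2\mathcal K$. The heat flow decreases $\cE$, and $\int_0^\infty\cE(P_sh)ds\le\|h\|_2^2/2$ for every $h$. Therefore
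\[
\int_0^S\cE(\fu_s)ds\le CS\mathcal K,\qquad \cE(\fu_s)\le\cE(\fu)\le C\ell\mathcal K .
\]
Splitting the integral at $s=S^{1/4}$ gives $\int_0^S\cE(\fu_s)(1+s)^{-1/2}ds\le CS^{7/8}\mathcal K$. Lemma \ref{lem:local} yields, for large $S$,
\begin{equation}\label{eq:profile}
\log\EE^\TT_\fu[e^{Z_S}]\le C\eps S\mathcal K+C_{\delta,\eps}S^{7/8}(1+\mathcal K).
\end{equation}
Finally, by \eqref{eq:entropy},
\[
\EE_{\mu_{\mathcal C}}[Z_S^+\one_{\mathcal A}]\le\HH(\mu_{\mathcal C}|\lambda_{\mathcal C})+\log\big(1+\EE_{\lambda_{\mathcal C}}[e^{Z_S}\one_{\mathcal A}]\big).
\]
Average over $\mathcal C$ and use \eqref{eq:condent}--\eqref{eq:profile}. We obtain
\[
\limsup_{S\to\infty}\frac1S\EE_\mu[Z_S^+]\le C_\mu\kappa^2+C\delta+C_{\mu,\kappa}\eps .
\]
Let $\eps\downarrow0$, and then $\delta,\kappa\downarrow0$. \qed

\section{Characterization of the Limit Velocities}\label{sec:velocity}

Let $\mu$ be stationary. By the ergodic theorem, the limits $\mathbf V=\lim X_t/t$ and $\mathbf N=\lim N_t/t$ exist $\PP_\mu$-almost surely and in $L^1$. They are invariant variables of a stationary Markov process, so they are almost surely functions of $\xi_0$.

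On $\{\mathbf N=0\}$, stationarity implies that the tracer never jumps. From any environment containing a hole, it jumps with positive probability. Hence, up to null sets,
\begin{equation}\label{eq:zero}
\{\mathbf N=0\}=\{\text{the tracer never jumps}\}=\{\xi_0=\full\}.
\end{equation}
If $\mu$ is a limit state, Lemma \ref{lem:limit}(iii) and Proposition \ref{prop:second} also give
\begin{equation}\label{eq:forward}
\E\cdot\mathbf V\ge\beta\mathbf N\qquad\PP_\mu\text{-almost surely.}
\end{equation}
It remains to show that $\mathbf V$ takes one fixed value when $\E\cdot\mathbf V>0$. The idea of outrunning the particles already seen is familiar from regeneration arguments, for instance \cite{HS}. The exponential weight used below is in the spirit of \cite{CQR}. Put $\e=\E/|\E|$.

\subsection{Escape from the Balls Behind the Tracer}

Let $\mathsf D_K$ be the event that no ball starting in $\{y\cdot\e\le-K\}$ is ever inspected.

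\begin{lemma}\label{lem:escape}
There is $c>0$ such that $\liminf_t\e\cdot X_t/t\ge c$ almost surely under $\PP$. Moreover $\PP[\mathsf D_K]\uparrow1$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Take $\delta$ from Proposition \ref{prop:jam} with $I'=I(\rho)/2$. Fix $\tau\ge\tau_0$ with $2/(\delta\log\tau)\le1/4$. The stationary measures form a compact set, on which $\EE_\mu[N_1]$ is continuous. By \eqref{eq:zero}, there is $c_1>0$ such that every stationary $\mu$ with $\EE_\mu[N_1]\le c_1/\beta$ satisfies $\mu(m_\tau>1-\delta)\ge1/2$.

Suppose that $\PP[\E\cdot X_t\le c_1t]\ge\exp(-I(\rho)t/(16\log t))$ along a sequence $t\to\infty$. The conditional laws are admissible. Their limit states satisfy $\EE_\mu[N_1]\le c_1/\beta$, by \eqref{eq:forward} and Lemma \ref{lem:limit}(ii). Proposition \ref{prop:jam} then gives $I(\rho)/16\ge I(\rho)/8$, a contradiction. The Borel--Cantelli lemma at integer times, with the Poisson bound on jumps in between, proves the first claim.

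Until it first becomes adjacent to the tracer, a ball follows the path obtained by obeying every bond clock. This path is a simple random walk. Almost surely, for large $n$, the neighbours of the tracer during $[n,n+1]$ lie in $\{|y|\le Cn,\ y\cdot\e\ge cn/2\}$. The expected number of these walks that start in $\{y\cdot\e\le0\}$ and reach that set by time $n+1$ is at most $Cn^2e^{-c'n}$. So only finitely many balls from this half-plane are ever inspected, which proves the second claim.
\end{proof}

\subsection{The Process of Inspected Balls}

Let $\zeta_t(y)=\xi_t(y)$ if the ball at $X_t+y$ has been inspected, and $\zeta_t(y)=*$ otherwise. Sites with $\zeta(y)\ne*$ are called \emph{marked}. Consider the filtration generated by the clocks and the inspected values. Given this information, the uninspected values are independent $\mathrm{Bern}(\rho)$ variables. Thus $\zeta_t$ is a Markov process on the compact space $\{0,1,*\}^{\ZZ^2\setminus\{0\}}$.

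We can start it from any $\zeta$ by giving independent values to the unmarked balls. We call this law $\PP_\zeta$. The law $\PP$ corresponds to $\zeta\equiv*$. The drift of the tracer in this filtration is
\[
w(\zeta)=\sum_zz\,q(z)\big(\one_{\{\zeta(z)=0\}}+(1-\rho)\one_{\{\zeta(z)=*\}}\big).
\]

Take an admissible sequence with limit state $\mu$. Along a further subsequence, the time-averaged laws of $\zeta_s$ converge to some $\hat\mu$. The proof of Lemma \ref{lem:limit}(i)--(ii) applies without change in the new filtration. So $\hat\mu$ is stationary, and the tracer's path has the same law under $\PP_{\hat\mu}$ as under $\PP_\mu$. Under $\PP_{\hat\mu}$ we have $\mathbf V=\bar v(\zeta_0)$ for an invariant function $\bar v$. By \eqref{eq:forward}, $\e\cdot\bar v\ge0$ almost everywhere.

For $\lambda>0$ define
\[
W_\lambda(\zeta)=\sum_{y\text{ marked}}e^{\lambda y\cdot\e},\qquad \mathcal B=\{\zeta:W_{1/j}(\zeta)=\infty\text{ for every integer }j\ge1\}.
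\]

\begin{lemma}\label{lem:front}
We have $\hat\mu(\mathcal B\cap\{\e\cdot\bar v>0\})=0$.
\end{lemma}

\begin{proof}
Fix a small $\lambda$. Put $W=W_\lambda$, $M=\lambda^{-2}$ and $Y=W/(M+W)$, with $Y=1$ when $W=\infty$. The function $Y$ is lower semicontinuous. Under $\PP$ we have $W(\zeta_0)=0$, and $W$ stays finite.

The exchanges act on $W$ through the discrete Laplacian of $e^{\lambda y\cdot\e}$, up to a bounded error near the origin. An inspection adds a bounded amount. A tracer jump by $z$ multiplies $W$ by $e^{-\lambda z\cdot\e}$, again up to a bounded error. So the generator $\hat L$ of $\zeta$ satisfies
\[
\hat LW\le(C\lambda^2-\lambda\,w\cdot\e)W+C,\qquad \sum_{\zeta'}\mathrm{rate}(\zeta\to\zeta')\,\frac{|W(\zeta')-W(\zeta)|}{M+W(\zeta)}\le C\lambda .
\]
Each ratio in the last sum is also at most $C\lambda$. By concavity,
\[
\hat L\log(M+W)\le-\lambda\,Y\,w\cdot\e+C\lambda^2 .
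\]
The martingale parts of $\log(M+W)$ and of the total variation of $Y$ are negligible, by example (a). Since $\log(M+W)$ starts at its minimum, we get, at $t=t_n$,
\[
\EE_{\QQ_n}\int_0^tY(\zeta_s)\,w(\zeta_s)\cdot\e\,ds\le C\lambda t+o(t),\qquad \EE_{\QQ_n}\big[\mathrm{TV}_{[0,t]}(Y)\big]\le C\lambda t+o(t).
\]
Fix $S\ge1$. The second bound lets us replace $w(\zeta_s)\cdot\e$ in the first by its average over $[s,s+S]$, with an error $CS\lambda t+o(t)$. Example (b) then lets us replace this average by $h_S(\zeta_s)$, where $h_S(\zeta)=\EE_\zeta[\e\cdot X_S]/S$ is continuous. Now $Yh_S\ge Yh_S^+-h_S^-$, and $Yh_S^+$ is lower semicontinuous. Therefore
\[
\hat\mu[Yh_S^+]\le\hat\mu[h_S^-]+CS\lambda .
\]
Let $\lambda=1/j\to0$. Since $Y=1$ on $\mathcal B$, we obtain $\hat\mu[\one_{\mathcal B}h_S^+]\le\hat\mu[h_S^-]$. As $S\to\infty$, $h_S$ converges in $L^1(\hat\mu)$ to $\e\cdot\bar v\ge0$. The lemma follows.
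\end{proof}

Let $\mathcal G_K$ be the set of $\zeta$ with no marked site in the half-plane $\Pi_K=\{y\cdot\e>-K\}$.

\begin{lemma}\label{lem:clean}
If $\zeta\notin\mathcal B$, then $\PP_\zeta[\zeta_1\in\mathcal G_K]>0$ for every $K$.
\end{lemma}

\begin{proof}
Choose $\lambda\le1$ with $W_\lambda(\zeta)<\infty$. There are finitely many marks in $\Pi_{K+2}$, while the strip $\Pi_{K+2}\setminus\Pi_K$ has infinitely many sites. Given $\eps>0$, we can therefore choose a square $\Lambda$ centred at the origin such that:
\begin{itemize}
\item it contains all the marks in $\Pi_K$, and at least as many unmarked sites outside $\Pi_K$;
\item the marks outside $\Lambda$ contribute at most $\eps$ to $W_\lambda$.
\end{itemize}
The set $\Lambda\setminus\{0\}$ is connected. So with positive probability, during $[0,1]$, no tracer clock rings, no bond leaving $\Lambda$ rings, and the exchanges inside $\Lambda$ move all its marks out of $\Pi_K$.

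The exchanges outside $\Lambda$ are independent of this event. At time $1$ the outside marks contribute at most $C\eps$ to $W_\lambda$ in expectation. A mark in $\Pi_K$ would contribute at least $e^{-\lambda K}$. For small $\eps$ there is no such mark, with conditional probability at least $1/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dich}}

Let $\Gamma\subset\{\e\cdot\bar v>0\}$ be an invariant set with $\hat\mu(\Gamma)>0$. The measure $\hat\mu(\cdot|\Gamma)$ is stationary. By Lemmas \ref{lem:front} and \ref{lem:clean}, it charges $\mathcal G_K$ for every $K$. We can thus choose $\zeta^K\in\Gamma\cap\mathcal G_K$ with
\[
\PP_{\zeta^K}\big[X_t/t\to\bar v(\zeta^K)\big]=1 .
\]
Couple $\PP_{\zeta^K}$ with $\PP$ by using the same clocks, and the same values for the balls starting in $\Pi_K$. This is possible because those balls are unmarked in both systems. On $\mathsf D_K$ the two tracers coincide forever. Hence
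\begin{equation}\label{eq:couple}
X_t/t\to\bar v(\zeta^K)\qquad\PP\text{-almost surely on }\mathsf D_K .
\end{equation}

First take $\QQ_n=\PP$. By Lemmas \ref{lem:escape} and \ref{lem:limit}(ii), $\hat\mu[\e\cdot\bar v]>0$, so we may use $\Gamma=\{\e\cdot\bar v>0\}$. The events $\mathsf D_K$ increase to an event of probability one. By \eqref{eq:couple}, $\bar v(\zeta^K)$ equals a fixed vector $v$ for all large $K$. Thus $X_t/t\to v$ almost surely under $\PP$, and $\E\cdot v>0$.

Now take any admissible sequence. If $\Gamma=\{\e\cdot\bar v>0,\ \bar v\ne v\}$ had positive measure, \eqref{eq:couple} would contradict the convergence just proved. So $\mathbf V=v$ on $\{\E\cdot\mathbf V>0\}$, almost surely under $\PP_\mu$. By \eqref{eq:forward}, this means that $\mathbf V=v\one_{\{\mathbf N>0\}}$. Taking expectations and using \eqref{eq:zero} proves the proposition, and completes the proof of Theorem \ref{th:main}. \qed

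\end{document}
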